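\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exa}[subsubsection]{Example}
\newcommand{\step}[1]{\par\medskip\noindent$\bullet$ \emph{#1}\par\nopagebreak\noindent}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Rc}{\mathcal R}
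\newcommand{\Sc}{\mathcal S}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\W}{\mathcal W}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\ag}{\mathfrak a}
\newcommand{\mg}{\mathfrak m}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sym}{Sym}

\title{Cone and projectivity theorems for regular algebraic stacks in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Mori's cone theorem for regular projective schemes of any dimension over $\Z$, over a $p$-adic ring, and more generally over any excellent regular affine base. It also holds for regular Deligne--Mumford stacks, with no tameness assumption. In the same generality we show that a regular proper stack has a projective coarse space unless it contains a rational curve whose opposite class lies in the closed cone of curves, and we deduce Kleiman's criterion. These results follow from one ampleness theorem, whose proof uses neither Kodaira-type vanishing nor a Frobenius morphism on the total space. An appendix gives the form of bend and break that we need on singular varieties.
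\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a proper scheme, or a proper algebraic stack, over a noetherian base $S$. The N\'eron--Severi groups of its geometric fibers are finitely generated. For schemes this is in~\cite{SGA6}, exp.~XIII, and for stacks it is a theorem of Brochard \cite[3.4.1]{Br}. Numerical classes of line bundles therefore live in a finite-dimensional space, and the curves span a closed cone $\NE$ in its dual. Finite generation leaves two questions open: whether there is an ample class at all, and what the cone looks like.

For a smooth space over $\mathbb C$, both answers are given by rational curves. If $X$ is projective, Mori's cone theorem~\cite{Mo} says that rational curves generate the part of $\NE$ on which the canonical class is negative; this holds for smooth varieties over any field. If $X$ is not projective, Peternell conjectured that it contains a rational curve, and proved it in dimension three~\cite{Pe}. Shokurov~\cite{Sh} derived the general case from the minimal model program, the necessary part of which is now in~\cite{BCHM}. Villalobos-Paz~\cite{VP} then showed that in characteristic zero one can find a rational curve $\Gamma$ with $-[\Gamma]\in\NE$, even if $X$ has $\Q$-factorial log terminal singularities. This gives Kleiman's criterion~\cite{Kl} for such spaces. For the status of that criterion on algebraic spaces, see~\cite{Ko21}.

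Over $\Z$ or $\Z_p$ much less is known. The natural objects are regular rather than smooth, and their fibers can be very singular and non-reduced. Mori's deformation argument then breaks down; Tanaka~\cite{Ta} points out that it already does so for regular varieties over an imperfect field. Kodaira vanishing fails, and the total space has no Frobenius morphism. As far as we know, in mixed characteristic the two questions have been answered only in low dimension, by means of the minimal model program. See \cite{BMP,TY} for threefolds, \cite{HW} for certain fourfolds, and the introduction of~\cite{VP} for projectivity in dimension three. For singular pairs in equal characteristic, see~\cite{LM} in characteristic zero and~\cite{Wa} for fourfolds in characteristic $p>5$.

In this article we answer both questions in every dimension. Let $\X$ be a regular Deligne--Mumford stack, proper over the spectrum $S$ of an excellent regular ring. Let $X$ be its coarse space, and let $n$ be the largest dimension of a closed fiber. We prove in~\ref{projectivity} that \emph{$X$ is projective over $S$ if and only if no rational curve $\Gamma$ in a closed fiber satisfies $-[\Gamma]\in\NE$}. We prove in~\ref{cone} that \emph{if $X$ is projective, the $K_{\X}$-negative extremal rays of $\NE$ are locally discrete and are spanned by rational curves with $0<-K_{\X}\cdot\Gamma\leq 2n$}. The residue fields may be imperfect and the stabilizers may be wild. Both statements are consequences of the ampleness theorem~\ref{main}, which is our main result. We do not treat singular total spaces, and we do not prove that extremal rays can be contracted.

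The general plan goes back to Kawamata~\cite{Ka}. One compares the canonical class of a subvariety $W$ with that of $\X$, and then applies bend and break on $W$. Kawamata makes the comparison with a vanishing theorem. In characteristic $p$, the Frobenius morphism can be used to cut down to subvarieties, as in~\cite{CTX}. Our substitute is elementary: we compute the determinant of the $m^{\mathrm{th}}$ infinitesimal neighbourhood of $W$ with two different filtrations. The powers of the ideal of $W$ give a multiple of $K_{\X}-K_W$. A filtration built from sections of line bundles gives a lower bound. In this computation the prime number $p$ is a local equation like any other. Averaging orders of vanishing along a filtration is a familiar device in diophantine approximation, see for instance~\cite{FW}.

\paragraph*{Contents.}
Section~\ref{sec_main} is devoted to the ampleness theorem. After some lemmas (\S\ref{prelim}), we compare the canonical classes of $\X$ and of one subvariety (\S\ref{one}), and we conclude by descending induction on the subvariety (\S\ref{general}). Section~\ref{sec_cor} contains the projectivity criterion, the cone theorem, and applications to arithmetic families. The appendix (\S\ref{appendix}) is independent of the rest. It produces rational curves on a normal variety without resolving its singularities in positive characteristic.

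\paragraph*{Notations and conventions.}
Throughout, $S$ is the spectrum of an excellent regular ring, and $\X$ is a connected regular Deligne--Mumford stack, proper over $S$. We do not assume that $\X\to S$ is flat. The base can thus be replaced by any closed subscheme of such an $S$, for instance by the spectrum of a finitely generated ring or of a complete noetherian local ring. Let $\pi:\X\to X$ be the coarse space~\cite{KM}. It is a normal algebraic space, proper over $S$, and $\pi$ is a homeomorphism. Let $n$ be the largest dimension of a closed fiber of $X\to S$.

If $\Y$ is a regular Deligne--Mumford stack of finite type over $S$, then $\Y\to S$ is a local complete intersection, and $K_{\Y}$ is the determinant of its cotangent complex. If $\Y$ lies over a closed point $s$, we get the same line bundle by working over $\kappa(s)$.

A $\Q$-line bundle (resp. an $\R$-line bundle) is an element of $\Pic\otimes\Q$ (resp. $\Pic\otimes\R$). We use additive notation and omit most pullbacks. An $\R$-line bundle is ample if it is a positive combination of ample line bundles. On an integral scheme or stack, $P\geq P'$ means that some positive multiple of $P-P'$ is a line bundle with a nonzero section. A coherent sheaf is \emph{generically generated} if its global sections generate it at the generic point.

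A \emph{subvariety} of $X$ is an integral closed subspace of a closed fiber. A \emph{curve} $\Gamma$ is a nonconstant morphism from a smooth connected projective curve over $\ov{\kappa(s)}$ to the geometric fiber at a closed point $s$. It is \emph{rational} if its source is $\PP^1$. The degree of $L$ on the source is written $L\cdot\Gamma$, and $L$ is nef if all these degrees are nonnegative. An $\R$-line bundle is \emph{big on} a subvariety $Z$ if it is big on one (hence every) normal projective variety that is generically finite and surjective over $Z$. On a point, everything is big. Bigness on $Z$ is an open convex condition, and it is preserved by adding a nef class.

\section{A relative ampleness theorem}\label{sec_main}

The goal of this section is Theorem~\ref{main}. Roughly speaking, it says that if $L$ is nef and positive on rational curves, then $K_{\X}+cD+NL$ is ample for $c$ small and $N$ large. Here $D$ is a line bundle supplied by Chow's lemma, so projectivity is not assumed. We will check that this class is big on each subvariety, beginning with those of largest dimension.

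\subsection{Preliminary lemmas}\label{prelim}

\begin{lem}\label{descent}
Every line bundle on $\X$ has a positive power that descends to $X$. Every line bundle on an open subspace of $X$ has a positive power that extends to $X$.
\end{lem}
\begin{proof}
\'Etale locally on $X$ we have $\X=[\Spec B/G]$ with $G$ a finite group. Since $B$ is finite over $B^G$, an equivariant line bundle $L$ has a generator $e$ locally on $\Spec B^G$. Then $\prod_g g(e)$ is an invariant generator of $L^{\otimes|G|}$. Hence, for $N$ sufficiently divisible, $\pi_*L^{\otimes N}$ is invertible with pullback $L^{\otimes N}$. For the second assertion, pull back to $\X$, extend (this is possible because $\X$ is regular), and descend a power.
\end{proof}

We will therefore identify $\Q$-line bundles on $\X$ and on $X$. This applies in particular to $K_{\X}$.

\begin{defi}
An \emph{ample pair} $(\ag,D)$ consists of a nonzero coherent ideal $\ag\subset\Oc_X$ and a line bundle $D$ on $X$ such that:
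\begin{itemize}
\item[a)] $\ag\otimes D$ is globally generated;
\item[b)] for every coherent sheaf $\Fc$ on $X$, the sheaf $\Fc\otimes\ag^t\otimes D^{\otimes t}$ is globally generated for $t\gg0$.
\end{itemize}
We denote by $\mu(\ag)$ the supremum of the orders of vanishing of $\ag\Oc_{\X}$ at the points of $\X$.
\end{defi}

If $X$ is projective and $D$ is very ample, then $(\Oc_X,D)$ is an ample pair with $\mu=0$.

\begin{lem}\label{pairs}
Ample pairs exist, and $\mu(\ag)$ is finite for each of them.
\end{lem}
\begin{proof}
By Chow's lemma \cite[Tag 088U]{St}, there is a birational morphism $b:X'\to X$ with $X'$ integral and closed in some $\PP^l_S$. As $X$ is normal, $b$ is an isomorphism over an open subspace $X^0$ whose complement has codimension at least two. After a Veronese embedding, \ref{descent} lets us assume that $\Oc(1)|_{X^0}$ extends to a line bundle $D$ on $X$. The coordinates extend to sections of $D$. Let $\ag\otimes D$ be the subsheaf they generate, and put $\Rc_t=\ag^t\otimes D^{\otimes t}$. Then $X'=\Proj\bigoplus\Rc_t$, because both are the closure in $\PP^l_X$ of the graph over $X^0$.

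Given $\Fc$, choose a surjection $\Oc_{X'}(-e)^{\oplus N}\to b^*\Fc$. For $t\gg0$, Serre's theorems for $b$ give a surjection
\[
\Rc_{t-e}^{\oplus N}=b_*\Oc_{X'}(t-e)^{\oplus N}\longrightarrow b_*\bigl((b^*\Fc)(t)\bigr)=\Fc\otimes\Rc_t .
\]
Its source is globally generated, which proves b).

To bound $\mu(\ag)$, work on an affine \'etale chart of $\X$. Let $Z$ be an integral closed subscheme with ideal $I$, and let $\nu$ be the order of $\ag$ at its generic point. By excellence, there is a dense open subset of $Z$ along which $Z$ is regular, $\ag\subset I^\nu$, and $\ag$ has nonzero image in every fiber of the vector bundle $I^\nu/I^{\nu+1}$. On this subset the order of $\ag$ is $\nu$. We conclude by noetherian induction.
\end{proof}

\begin{lem}\label{section}
Let $M$ be a line bundle that is big on a subvariety $Z$, and let $W\subsetneq Z$ be a closed subspace. Then some positive power of $M|_Z$ has a nonzero section vanishing on $W$.
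\end{lem}
\begin{proof}
Let $b:Z'\to Z$ be birational with $Z'$ normal and projective, let $I$ be the ideal of $W$ in $Z$, and let $d=\dim Z$. The dimension of $H^0(Z',M^{\otimes a})$ grows like $a^d$. The support of $b_*\Oc_{Z'}/I$ has dimension less than $d$, so its twist by $M^{\otimes a}$ has only $O(a^{d-1})$ independent sections.
\end{proof}

The next lemma makes bigness uniform in the subvariety.

\begin{lem}\label{uniform}
Let $V\subset\Pic(X)\otimes\R$ be spanned by finitely many line bundles. Let $M_0,L\in V$ with $L$ nef, and put $M_N=M_0+NL$. Let $\Sc$ be a set of subvarieties over one closed point $s$, such that a subvariety containing a member of $\Sc$ is itself in $\Sc$. Assume that for each $Z\in\Sc$ some $M_N$ is big on $Z$. Then there are an $N$ and a neighbourhood $\Omega$ of $M_N$ in $V$ whose elements are big on every member of $\Sc$.
\end{lem}
\begin{proof}
If $(N,\Omega)$ works for some subvarieties, so does $(N',\Omega+(N'-N)L)$ for $N'\geq N$. Thus finitely many sets of subvarieties can be treated simultaneously. By noetherian induction on the closed subset $Y\subset X_s$, we prove the assertion for the members of $\Sc$ contained in $Y$.

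We may assume that $Y$ is irreducible. We may also assume that $Y\in\Sc$, since otherwise it contains no member. On a normal projective birational model $Y'\to Y$, write $M_N=P+E$ with $P$ ample and $E$ an effective $\R$-divisor. Let $Y_1\subsetneq Y$ be the union of the image of $E$ and of the locus over which $Y'\to Y$ is not an isomorphism. Small perturbations of $P$ are ample. So every element of $V$ close to $M_N$ is big on every subvariety of $Y$ not contained in $Y_1$. The induction hypothesis applies to $Y_1$.
\end{proof}

\subsection{The case of one subvariety (infinitesimal neighbourhoods)}\label{one}

Fix a subvariety $W$ of positive dimension, lying over the closed point $s$. Let $\W\subset\X$ be its reduced preimage, $\Ic$ the ideal of $\W$, and $r\geq0$ its codimension in $\X$. A coherent sheaf is \emph{negligible} if it vanishes at the generic point of $\W$. To \emph{shrink} means to remove from $X$ and $\X$ a closed subset of $W$ of codimension at least two in $W$. For $m\geq1$ we put
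\[
a_m=\binom{m+r-1}{r},\qquad b_m=\sum_{k=1}^{m-1}a_k=\binom{m+r-1}{r+1}.
\]
Thus $a_m$ is the generic length of $\Oc_{\X}/\Ic^m$. We will use the identities
\begin{equation}\label{binom}
b_m=\frac{m-1}{r+1}\,a_m,\qquad \binom{m+r}{r+1}=ma_m-rb_m .
\end{equation}

We first construct the filtration that will give the lower bound.

\begin{lem}\label{devissage}
Let $M$ be a line bundle on $X$ that is big on every subvariety strictly containing $W$. Then there is a coherent sheaf $\Gc$ on $\W$ with the following property. For every $m$, the sheaf $\Oc_{\X}/\Ic^m$ has a finite filtration each graded piece of which is negligible or is a quotient of $\Gc\otimes M^{\otimes -j}$ for some integer $j\geq0$.
\end{lem}
\begin{proof}
Call a coherent sheaf $\Fc$ on $\X$ \emph{good} if there is a $\Gc$ such that all the $\Fc/\Ic^m\Fc$ have such filtrations. A filtration of this kind induces one on any quotient. Hence an extension of good sheaves is good: take the direct sum of the two sheaves $\Gc$.

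We prove by noetherian induction on the support that every $\Fc$ is good. By the above we may assume that $\Fc$ is a module over an integral closed substack $\Zc$, and that sheaves with support strictly contained in $\Zc$ are good. If $\Zc$ does not contain $\W$, then $\Fc$ is negligible. If $\Zc=\W$, take $\Gc=\Fc$.

Suppose now that $\Zc\supsetneq\W$. For some $a\geq0$ there is a nonzero section $\sigma$ of $M^{\otimes a}|_{\Zc}$ vanishing on $\W$. Indeed, if $\Zc$ lies over $s$ this follows from~\ref{section}. If not, take $a=0$ and a function on $S$ that vanishes at $s$ but not on $\Zc$. Let $\sigma^i\Fc\subset\Fc$ be the image of $\Fc\otimes M^{\otimes-ai}$. The sheaf $\Fc_1=\Fc/\sigma\Fc$ is good by induction. Since $\sigma^m\Fc\subset\Ic^m\Fc$, the $\sigma^i\Fc$ induce a finite filtration of $\Fc/\Ic^m\Fc$. Its $i^{\mathrm{th}}$ graded piece is a quotient of $(\Fc_1/\Ic^m\Fc_1)\otimes M^{\otimes-ai}$. So $\Fc$ is good, with the same $\Gc$ as $\Fc_1$.
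\end{proof}

Next comes the upper bound. When $\W$ is regular it is an immediate computation. The point is that the singularities of $\W$ cost only a term of order $a_m$, which is small compared with $b_m$.

\begin{lem}\label{determinant}
After shrinking, the normalization $\wt\W$ of $\W$ is regular and carries an effective divisor $\Sigma$ with the following property. Let $m\geq1$, and take any finite filtration of $\Oc_{\X}/\Ic^m$ whose graded pieces $\Qc_\alpha$ are negligible or are $\Oc_{\W}$-modules. Let $\Ec_\alpha$ be the pullback of $\Qc_\alpha$ to $\wt\W$, modulo torsion. Then
\[
b_m(K_{\X}-K_{\wt\W})+a_m\Sigma\ \geq\ \sum_\alpha\det\Ec_\alpha .
\]
\end{lem}
\begin{proof}
\step{Embedded resolution in codimension one.}
If $\W$ is not regular, we shrink so that its singular locus is regular and of pure codimension one in $\W$. We blow up $\X$ along this locus, and shrink so that the strict transform of $\W$ is finite over $\W$. It is not isomorphic to $\W$, since the maximal ideal of a singular local ring of dimension one is not invertible. We repeat with the strict transform. The process stops because the normalization is finite.

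We obtain $\beta:\wt\X\to\X$ with $\wt\X$ regular, and the strict transform of $\W$ is the regular stack $\wt\W$. Let $\wt\Ic$ be its ideal. All the centers have codimension $r+1$. Therefore $K_{\wt\X}=\beta^*K_{\X}+F$, where $F$ is $r$ times the sum of the total transforms of the exceptional divisors.

\step{Two computations of a determinant.}
Coherent sheaves on the regular stack $\wt\W$ have determinants, additive in exact sequences. A coherent sheaf on $\wt\X$ supported on $\wt\W$ has a finite filtration whose graded pieces are $\Oc_{\wt\W}$-modules. The sum of their determinants does not depend on the filtration, because two filtrations have refinements with isomorphic graded pieces. We call it the determinant of the sheaf.

Put $\wt\Qc=\Oc_{\wt\X}/\wt\Ic^m$. The conormal bundle $\wt\Ic/\wt\Ic^2$ has rank $r$ and determinant $K_{\wt\X}-K_{\wt\W}$. Its $k^{\mathrm{th}}$ symmetric power has determinant $a_k(K_{\wt\X}-K_{\wt\W})$ for $k\geq1$. So the $\wt\Ic$-adic filtration gives
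\[
\det\wt\Qc=b_m(K_{\X}+F-K_{\wt\W}).
\]

On the other hand, $\beta$ is an isomorphism at the generic point of $\W$, so the given filtration defines a filtration of $\wt\Qc$ at that point. We extend it by saturation: a section of $\wt\Qc$ belongs to a step if it does so generically. The graded pieces $\wt\Ec_\alpha$ have no nonzero section with smaller support, so they are torsion-free $\Oc_{\wt\W}$-modules. The natural map from $\beta^*\Qc_\alpha$ to $\wt\Ec_\alpha$ has image $\Ec_\alpha$ and torsion cokernel. Hence
\[
\det\wt\Qc=\sum_\alpha\det\Ec_\alpha+\Theta,
\]
where $\Theta$ is the effective divisor given by the lengths of the $\wt\Ec_\alpha/\Ec_\alpha$. It remains to find $\Sigma$, independent of $m$ and of the filtration, such that the divisor $\Theta-b_mF|_{\wt\W}+a_m\Sigma$ is effective. Only the finitely many components of $F|_{\wt\W}$ need attention.

\step{The colength created by one blow-up.}
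Let $y$ be a geometric generic point of such a component. Let $R_0\to\dots\to R_l$ be the strictly henselian local rings of the successive blow-ups at the images of $y$, omitting the steps that are isomorphisms there. They are regular of dimension $r+1$. Write $\mg_i$ for the maximal ideal of $R_i$, and $\mg_iR_{i+1}=z_iR_{i+1}$. Then $F$ has local equation $f=\prod z_i^r$.

Put $B=R_l/\wt\Ic R_l$, a discrete valuation ring, and $Q=R_l/\wt\Ic^mR_l$, a successive extension of $a_m$ copies of $B$. The morphism between the $m^{\mathrm{th}}$ neighbourhoods of $\wt\W$ and $\W$ is finite and is generically an isomorphism. Hence $Q$ is finite over $R_0$, and the image $Q_i$ of $R_i$ in $Q$ has finite colength.

Let $e_i=\ell_{R_i}(B/z_iB)\geq1$. Multiplication by $z_i$ is injective on $Q$, so
\[
\ell_{R_i}(Q_{i+1}/z_i^mQ_{i+1})=\ell_{R_i}(Q/z_i^mQ)=e_i\,m\,a_m .
\]
The image of $Q_i$ in $Q_{i+1}/z_i^mQ_{i+1}$ is a quotient of $R_i/\mg_i^m$, which has length $\binom{m+r}{r+1}$. By~\eqref{binom},
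\[
\ell_{R_i}(Q_{i+1}/Q_i)\ \geq\ e_i\,ma_m-(ma_m-rb_m)\ \geq\ e_i\,r\,b_m .
\]
From now on we take lengths over $R_0$; this multiplies both sides by a residue degree. Summing over $i$, we get
\begin{equation}\label{colength}
\ell(Q/Q_0)\ \geq\ b_m\,\ell(B/fB).
\end{equation}

\step{Passing to the graded pieces.}
Let $E_\alpha\subset\wt E_\alpha$ be the stalks of $\Ec_\alpha\subset\wt\Ec_\alpha$ at $y$. The filtration of $Q$ induces one on $Q_0$, whose graded pieces are $R_0$-submodules $G_\alpha\subset\wt E_\alpha$. We have $\sum\ell(\wt E_\alpha/G_\alpha)=\ell(Q/Q_0)$. Moreover $E_\alpha\subset BG_\alpha$, since the map from $\Oc_{\X}/\Ic^m$ to $Q$ lands in $Q_0$.

Choose $\kappa\neq0$ in $B$ such that $\kappa B$ lies in the image of $R_0$. It does not depend on $m$. Then $\kappa BG_\alpha\subset G_\alpha$, and the $BG_\alpha$ are free $B$-modules of total rank $a_m$. So $\sum\ell(BG_\alpha/G_\alpha)\leq a_m\,\ell(B/\kappa B)$. With~\eqref{colength} this gives
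\[
\sum_\alpha\ell(\wt E_\alpha/E_\alpha)\ \geq\ b_m\,\ell(B/fB)-a_m\,\ell(B/\kappa B).
\]
It suffices to take the valuation of $\kappa$ as the coefficient of $\Sigma$ at $y$.
\end{proof}

Let $\ov W$ be the normalization of the coarse space of $\W$. It is finite and surjective over $W$, but for a wild stack it need not be birational to $W$. Fix a birational morphism $W'\to\ov W$ from a normal projective variety, and an ample line bundle $H$ on $W'$. An open subset $U\subset W'$ is called \emph{large} if it is regular and maps isomorphically onto an open subspace of $\ov W$ whose complement has codimension at least two.

\begin{prop}\label{subadj}
Let $(\ag,D)$ be an ample pair, and let $c>0$ be a rational number with $c\,\mu(\ag)<1$. Let $M$ be a $\Q$-line bundle on $X$ that is big on every subvariety strictly containing $W$. Then there are a large open subset $U\subset W'$ and rational numbers $\lambda\geq0$, $\epsilon>0$ such that
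\[
K_{\X}+cD+\lambda M\ \geq\ K_U+\epsilon H\qquad\text{on } U.
\]
\end{prop}
\begin{proof}
We may assume that $M$ is a line bundle. Let $\Gc$ be as in~\ref{devissage}.

\step{Choices independent of $m$.}
The stack $\W$ has a finite cover by a scheme \cite[16.6]{LMB}. Using Chow's lemma, we get a normal projective variety $T$ with compatible generically finite surjections $\rho:T\to\W$ and $T\to W'$. The pullback of $H$ to $T$ is big. Let $g:T\to X$ be the induced morphism, and put $\Ac_t=g^*(\ag^t\otimes D^{\otimes t})$. This is a pullback of modules, not of ideals, so it is generically nonzero even if $\ag$ vanishes on $W$.

The map $g^*g_*H^{\otimes-1}\to H^{\otimes-1}$ is generically surjective, because $g$ is finite over the generic point of $W$. By the definition of an ample pair, applied to $\Fc=g_*H^{\otimes-1}$, there is an $e\geq1$ such that $\Ac_e\otimes H^{\otimes-1}$ is generically generated. Since $\Ac_1$ is globally generated and $\Ac_t\otimes\Ac_{t'}$ surjects onto $\Ac_{t+t'}$, we see that
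\begin{equation}\label{gain}
\Ac_t\otimes H^{\otimes-\lfloor t/e\rfloor}\ \text{ is generically generated for all } t\geq0 .
\end{equation}

Shrink so that~\ref{determinant} applies, the preimage $U\subset W'$ of what remains of $W$ is large, and its preimage $T^\circ\subset T$ is finite over $U$. By normality we have morphisms $T^\circ\to\wt\W\to U$. An integral Deligne--Mumford stack is generically an \'etale gerbe over its coarse space, so $\wt\W\to U$ is generically \'etale. Its cotangent complex is locally a generically bijective map between two vector bundles. Taking the determinant, we get $K_{\wt\W}\geq K_U$.

Finally, since $H$ is big on $T$, we can choose an integer $h\geq0$ such that $\rho^*\Gc\otimes H^{\otimes h}$ is generically generated, and such that $hH\geq D$ and $hH\geq\Sigma$ on $T^\circ$.

\step{A filtration of $\Qc=\Oc_{\X}/\Ic^m$.}
Let $\nu\leq\mu(\ag)$ be the order of $\ag$ at the generic point of $\W$, and let $\ell_t$ be the generic length of $\ag^t\Qc$. We claim that $\sum_{t\geq1}\ell_t\geq cb_m$ for $m$ large. If $\nu=0$, the sum is infinite. If $\nu\geq1$, multiplication by the $t^{\mathrm{th}}$ power of an element of order $\nu$ shows that $\ell_t\geq a_{m-t\nu}$, where $a_k=0$ for $k\leq0$. As the $a_k$ are nondecreasing, $\nu\sum_{t\geq 1}\ell_t\geq b_{m-\nu+1}$. The claim follows, because $c\nu<1$ and $b_{m-\nu+1}/b_m$ tends to~$1$.

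Let $u$ be the least integer such that $\tau=\sum_{t=1}^u\ell_t\geq cb_m$. Then
\[
cb_m\leq\tau\leq cb_m+a_m .
\]
Consider the filtration $\Qc\supset\ag\Qc\supset\dots\supset\ag^u\Qc\supset0$. For $0\leq t\leq u$, its $t^{\mathrm{th}}$ graded piece is a quotient of $\pi^*(\ag^t)\otimes\Qc$. We refine this piece by the image of the filtration of~\ref{devissage}. We obtain a filtration of $\Qc$ whose non-negligible graded pieces $\Qc_\alpha$ are quotients of
\[
\pi^*(\ag^{t_\alpha})\otimes\Gc\otimes M^{\otimes-j_\alpha},\qquad j_\alpha\geq0 .
\]
Their generic ranks $r_\alpha$ satisfy $\sum r_\alpha=a_m$ and $\sum t_\alpha r_\alpha=\tau$. Put $\iota=\sum j_\alpha r_\alpha$.

\step{Conclusion.}
Let $\Ec_\alpha$ be as in~\ref{determinant}. It is locally free of rank $r_\alpha$ outside codimension two. By~\eqref{gain} and the choice of $h$, its pullback to $T^\circ$ becomes generically generated after twisting by $t_\alpha D+j_\alpha M+(h-\lfloor t_\alpha/e\rfloor)H$. The top exterior power of this twist thus has a nonzero section, which extends across codimension two since $T^\circ$ is normal. Summing over $\alpha$ and using~\ref{determinant}, we find on $T^\circ$
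\[
b_m(K_{\X}-K_U)+a_m\Sigma\ \geq\ \sum_\alpha\det\Ec_\alpha\ \geq\ -\tau D-\iota M+\Bigl(\frac{\tau}{e}-(h+1)a_m\Bigr)H .
\]
Now $a_m\Sigma\leq a_mhH$ and $(\tau-cb_m)D\leq a_mhH$. Dividing by $b_m$, we get
\[
K_{\X}+cD+\frac{\iota}{b_m}M\ \geq\ K_U+\Bigl(\frac ce-(3h+1)\frac{a_m}{b_m}\Bigr)H .
\]
By~\eqref{binom}, the coefficient of $H$ is positive for $m$ large. All the terms come from $U$. Taking the norm along the finite morphism $T^\circ\to U$ gives the same inequality on $U$.
\end{proof}

\subsection{General case (descending induction)}\label{general}

We use two standard facts about algebraic spaces. A line bundle on a proper algebraic space over a field is ample if its top self-intersection on every integral closed subspace of positive dimension is positive \cite[3.11]{Ko90}. A line bundle on $X$ that is ample on a fiber is ample over a neighbourhood of the corresponding point of $S$ \cite[Tag 0D3A]{St}. It follows that a $\Q$-line bundle that is big on all subvarieties over $s$ is ample over a neighbourhood of $s$. Indeed it is nef on $X_s$, and a nef and big class has positive top self-intersection.

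\begin{thm}\label{main}
Let $(\ag,D)$ be an ample pair, and let $c>0$ be a rational number with $c\,\mu(\ag)<1$. Let $L_0$ and $L_1$ be nef $\R$-line bundles on $X$. Assume that every rational curve $\Gamma$ satisfies
\[
L_0\cdot\Gamma\geq2n\qquad\text{or}\qquad L_1\cdot\Gamma>0 .
\]
Then $K_{\X}+cD+L_0+NL_1$ is ample for all sufficiently large $N$. In particular $X$ is a projective $S$-scheme.
\end{thm}
\begin{proof}
Put $M_N=K_{\X}+cD+L_0+NL_1$ for real $N\geq0$. Let $V$ be a subspace of $\Pic(X)\otimes\R$ spanned by finitely many line bundles and containing $K_{\X}$, $D$, $L_0$ and $L_1$.

\step{For every subvariety $W$, some $M_N$ is big on $W$.}
We may assume that $\dim W>0$ and, by descending induction on the dimension, that the assertion holds for all subvarieties strictly containing $W$. By~\ref{uniform}, for some $N$ we can write $M_N=\sum t_iP_i$, where the $t_i$ are positive and the $P_i$ are $\Q$-line bundles, each big on all these subvarieties. Choose $W'$ and $H$ as in~\S\ref{one}. Proposition~\ref{subadj} gives a large open subset $U$, and rational numbers $\epsilon>0$ and $\lambda_i\geq0$, such that
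\begin{equation}\label{first}
K_{\X}+cD+\lambda_iP_i\ \geq\ K_U+\epsilon H\qquad\text{on } U \text{, for all } i .
\end{equation}

Let $\Gamma$ be a rational curve in $W'$ meeting $U$. Its image in $X$ is not a point, so $L_0\cdot\Gamma\geq2n$ or $L_1\cdot\Gamma>0$. On the curves of $W'$ with $H\cdot\Gamma<8n/\epsilon$, the degree of any given line bundle is a bounded integer. Hence $L_1\cdot\Gamma$ takes only finitely many values on them. It follows that for $N'$ large, the ample class
\[
P=\frac\epsilon4H+L_0+N'L_1
\]
has degree at least $2n$ on every rational curve meeting $U$. By~\ref{rational} in the appendix, every $\Q$-line bundle $L'\in V$ close enough to $L_0+N'L_1$ satisfies
\begin{equation}\label{second}
K_U+\frac\epsilon2H+L'\ \geq\ 0\qquad\text{on } U .
\end{equation}
Together, \eqref{first} and~\eqref{second} give $K_{\X}+cD+\lambda_iP_i+L'\geq\frac\epsilon2H$ on $U$. The left side comes from $X$. So the sections of its multiples on $U$ extend to the normal space $\ov W$, and it is big on $W$.

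Now $L_0+N'L_1$ is a convex combination of such classes $L'$. Hence $M_{N'}+\lambda_iP_i$ is big on $W$ for all $i$. If some $\lambda_i$ is zero, we are done. Otherwise we add these classes with the weights $t_i/\lambda_i$. We find that $vM_{N'}+M_N$ is big on $W$, where $v=\sum t_i/\lambda_i$. This class is $(1+v)M_{N''}$ with $N''=(vN'+N)/(1+v)$, which proves the assertion.

\step{Ampleness.}
Let $s$ be a closed point. Apply~\ref{uniform} to the set of all subvarieties over $s$. We get an $N_s$ and finitely many $\Q$-line bundles, big on all these subvarieties, whose convex hull is a neighbourhood of $M_{N_s}$ in $V$. They are all ample over some open neighbourhood $S_s$ of $s$. So for $N\geq N_s$, every class close to $M_N$ is big on every subvariety lying over $S_s$.

Finitely many of the $S_s$ cover $S$. For $N$ large, every $\Q$-line bundle in $V$ close to $M_N$ is therefore big on all subvarieties. It is then ample locally on $S$, hence ample. As $M_N$ is a convex combination of such classes, it is ample.
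\end{proof}

\section{Corollaries, examples and applications}\label{sec_cor}

Let $N^1$ be the space of $\R$-line bundles on $X$ modulo those of degree zero on all curves. It is finite-dimensional. Over a field this follows from \cite[3.4.1]{Br}, and over a noetherian base it is proved in \cite[\S4]{LM}. Let $\NE$ be the closed convex cone spanned by the curves in the dual space. When $X$ is projective, Kleiman's criterion holds: a class is ample if and only if it is positive on $\NE\setminus\{0\}$ (\cite{Kl}, \cite[\S4.3]{LM}). In that case $\NE$ contains no line.

\subsection{Projectivity criteria}

\begin{thm}\label{projectivity}
The following conditions are equivalent:
\begin{itemize}
\item[(i)] $X$ is a projective $S$-scheme;
\item[(ii)] there is no rational curve $\Gamma$ with $-[\Gamma]\in\NE$;
\item[(iii)] some nef $\R$-line bundle has positive degree on every rational curve.
\end{itemize}
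\end{thm}
\begin{proof}
An ample line bundle is nonnegative on $\NE$ and positive on curves, so (i) implies (ii). Assume (ii), and let $L$ lie in the relative interior of the nef cone. If $L\cdot\Gamma=0$, then every nef class vanishes on $\Gamma$, and $-[\Gamma]\in\NE$ by biduality. So $L$ satisfies (iii). Finally (iii) implies (i), by~\ref{pairs} and by~\ref{main} with $L_0=0$.
\end{proof}

\begin{cor}[Kleiman's criterion]
A line bundle $L$ on $X$ is ample if and only if it is positive on $\NE\setminus\{0\}$ and on every rational curve.
\end{cor}
\begin{proof}
In both cases $X$ is projective, by~\ref{projectivity}. The usual criterion then applies.
\end{proof}

\begin{cor}\label{nocurves}
If the closed fibers of $X$ contain no rational curve, then $X$ is projective over $S$ and $K_{\X}$ is nef.
\end{cor}
\begin{proof}
By~\ref{main} with $L_0=L_1=0$, the class $K_{\X}+cD$ is ample for all small rational $c>0$.
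\end{proof}

\begin{rem}
Regularity cannot be weakened to normality. Over a normal local base of dimension two, Raynaud constructs a torsor under an elliptic curve that is not projective \cite[XIII~3.2]{Ra}. Its total space is normal, and its fibers contain no rational curve.
\end{rem}

\subsection{The cone theorem}

\begin{thm}\label{cone}
Assume that $X$ is projective over $S$. Let $\Rc$ be the set of rational curves $\Gamma$ with $0<-K_{\X}\cdot\Gamma\leq2n$. Then
\[
\NE=\NE_{K_{\X}\geq0}+\sum_{\Gamma\in\Rc}\R_{\geq0}[\Gamma].
\]
Moreover, for every ample $\R$-line bundle $A$, the curves $\Gamma\in\Rc$ with $(K_{\X}+A)\cdot\Gamma<0$ have only finitely many numerical classes.
\end{thm}
\begin{proof}
The classes of curves lie in a lattice, and the part of $\NE$ on which an ample class is at most a given constant is compact. So curves of bounded degree have finitely many classes. This gives the last assertion, since the curves in question satisfy $A\cdot\Gamma<2n$. Let $\Cc$ be the right side of the formula.

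\step{The cone $\Cc$ is dense in $\NE$.}
Suppose not. Then some class is positive on $\ov\Cc\setminus\{0\}$ and negative somewhere on $\NE$. Adding a suitable multiple of an ample class, we get a nef class $M$ that is not ample and is positive on $\ov\Cc\setminus\{0\}$. In particular $K_{\X}$ is negative on the nonzero elements of $\NE\cap M^\perp$. By compactness, $A=aM-K_{\X}$ is ample for some $a>0$.

Let $D$ be very ample, and let $c>0$ be a rational number such that $L_0=A-cD$ is ample. The class $K_{\X}+cD+L_0+NM=(a+N)M$ is never ample. By~\ref{main}, applied with $\ag=\Oc_X$ and $L_1=M$, there is a rational curve $\Gamma$ with
\[
M\cdot\Gamma=0\qquad\text{and}\qquad(A-cD)\cdot\Gamma<2n .
\]
As $c$ tends to $0$, these curves have finitely many classes. So one of them satisfies $A\cdot\Gamma\leq2n$. But $-K_{\X}\cdot\Gamma=A\cdot\Gamma$, so $\Gamma\in\Rc$. This contradicts $M\cdot\Gamma=0$.

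\step{The cone $\Cc$ is equal to $\NE$.}
For $A$ ample, let $\Cc_A$ be the sum of $\NE_{K_{\X}+A\geq0}$ and of the finitely many rays spanned by the curves of $\Rc$ on which $K_{\X}+A$ is negative. It is closed, being a finite sum of closed subcones of a closed cone that contains no line. It contains $\Cc$, so $\Cc_A=\NE$. An extremal ray on which $K_{\X}$ is negative is $(K_{\X}+A)$-negative for $A$ small, so it is spanned by a curve of $\Rc$. Since $\NE$ is the convex hull of its extremal rays, $\Cc=\NE$.
\end{proof}

\begin{cor}
If $A$ is an ample line bundle on $X$, then $K_{\X}+(2n+1)A$ is ample. If $-K_{\X}$ is ample, then the nef cone is rational polyhedral.
\end{cor}
\begin{proof}
For the first assertion, choose $m$ such that $D=mA$ is very ample, and apply~\ref{main} with $\ag=\Oc_X$, $c=1/m$, $L_0=2nA$ and $L_1=0$. The second follows from~\ref{cone}, with $-K_{\X}/2$ as the ample class.
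\end{proof}

\subsection{Arithmetic families}

\begin{exa}
Let $X$ be a regular projective model, over $\Z_p$, of a variety of dimension $n$. We make no assumption on the special fiber. If $K_X$ is not nef, then by~\ref{cone} the geometric special fiber contains a rational curve with $0<-K_X\cdot\Gamma\leq2n$.

For $n=1$, the mechanism is a familiar one. Let $W$ be a component of the special fiber. No subvariety strictly contains $W$, so we can take $M=0$ in~\ref{subadj}. Letting $c$ tend to $0$, we get $\deg K_{\ov W}\leq K_X\cdot W$. Classically, this comes from adjunction and the inequality $W^2\leq0$.
\end{exa}

The next corollary requires a hypothesis on one fiber only. It brings us back to the Picard functor, which for a non-projective family is a priori only an algebraic space.

\begin{cor}
Let $s$ be any point of $S$, and assume that the geometric fiber of $X$ at $s$ contains no rational curve. Then $X$ is projective over an open neighbourhood $S'$ of $s$. If moreover $X$ is smooth over $S$ with geometrically connected fibers, then $\Pic_{X/S}$ is a scheme over $S'$.
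\end{cor}
\begin{proof}
Coarse spaces commute with localization on $S$. Apply~\ref{nocurves} over $\Spec\Oc_{S,s}$, and spread out an ample line bundle. The last assertion is then Grothendieck's existence theorem for flat projective families with geometrically integral fibers \cite[3.1]{FGA}.
\end{proof}

\begin{exa}
The corollary applies to torsors under abelian schemes over $S$, where the projectivity is due to Raynaud~\cite{Ra}. It also shows that a regular proper algebraic space over $\Z_p$ whose geometric special fiber contains no rational curve is a projective scheme, however non-reduced that fiber may be.
\end{exa}

\section{Appendix: Rational curves on singular varieties}\label{appendix}

A smooth projective variety whose canonical class is not pseudo-effective is uniruled. In~\S\ref{general} we needed a quantitative form of this fact for a normal variety over an arbitrary field, whose canonical divisor need not be $\Q$-Cartier. The proof is an adaptation of the argument of Miyaoka and Mori~\cite{MM}.

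\subsection{The results that we use}

In a)--d), $Y$ is a projective variety of dimension $d$ over an algebraically closed field, and $f:C\to Y$ is a nonconstant morphism from a smooth connected projective curve.

\begin{itemize}
\item[a)] If an $\R$-line bundle on $Y$ is not pseudo-effective, then for every dense open subset $U$ it has negative degree on some curve meeting $U$. (See~\cite{BDPP}, and \cite[2.22]{FL} for arbitrary characteristic.)
\item[b)] If $f(C)$ meets the smooth locus of $Y$, then by \cite[I.2.16]{Ko96}
\[
\dim_{[f]}\Mor(C,Y)\geq\dim\Hom(f^*\Omega_Y,\Oc_C)-\dim\Ext^1(f^*\Omega_Y,\Oc_C).
\]
\item[c)] Let $B\subset C$ be finite and nonempty, and let $P$ be an ample $\Q$-line bundle. Assume that the space of morphisms agreeing with $f$ on $B$ has positive dimension at $[f]$. Then some rational curve $\Gamma$ meeting $f(B)$ satisfies $P\cdot\Gamma\leq2(P\cdot f)/|B|$ \cite[Prop.~3.5]{De}.
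\item[d)] If $Y$ is smooth, $K_Y\cdot f<0$ and $P$ is nef, then through every point of $f(C)$ there passes a rational curve $\Gamma$ with $P\cdot\Gamma\leq2d\,(P\cdot f)/(-K_Y\cdot f)$ (\cite{MM}, \cite[II.5.8]{Ko96}).
\item[e)] Let $U$ be a regular variety over a field $k$ that is algebraically closed in the function field of $U$. Let $U_1$ be the regular locus of the normalization of $(U_{\ov k})_{\mathrm{red}}$. Then the pullback of $K_U$ to $U_1$ is the sum of $K_{U_1}$ and of an effective divisor. (This is \cite[Thm.~1.1]{Ta} in positive characteristic, and it is clear in characteristic zero.)
\end{itemize}

\subsection{A criterion for effectivity}

\begin{prop}\label{rational}
Let $Y$ be a normal projective variety of dimension $d\geq1$ over a field $k$, and let $U\subset Y$ be a regular dense open subset. Let $P$ be an ample $\R$-line bundle on $Y$ such that $P\cdot\Gamma\geq2d$ for every rational curve $\Gamma:\PP^1_{\ov k}\to Y_{\ov k}$ meeting $U$. Then $K_U+P'\geq0$ on $U$, for every $\Q$-line bundle $P'$ on $Y$ such that $P'-P$ is ample.
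\end{prop}
\begin{proof}
\step{We can assume that $k$ is algebraically closed.}
Replacing $k$ by $H^0(Y,\Oc_Y)$ does not change $K_U$, and puts us in the situation of e). Let $Y_1$ be the normalization of $(Y_{\ov k})_{\mathrm{red}}$. The hypothesis holds for $(Y_1,U_1)$. If the conclusion holds there, then by e) some multiple of $K_U+P'$ has a nonzero section on $U_1$. By normality it extends to the preimage of $U$ in $Y_1$. It is defined over a finite normal cover of $U$, and its norm is the section we want.

\step{A substitute for the canonical bundle.}
We construct a projective birational morphism $Y_0\to Y$ that is an isomorphism over $U$, and a line bundle $K^\sharp$ on $Y_0$ extending $K_U$. In characteristic zero, take a resolution and its canonical bundle.

In characteristic $p$, embed $Y$ in a projective space $\PP$, with ideal $\Ic$ and codimension $e$. Choose $Y_0$ so that the pullback of $\bigwedge^e(\Ic/\Ic^2)$, modulo torsion, is a line bundle $\Jc$. Put $K^\sharp=K_{\PP}-\Jc$. Let $f:C\to Y$ be a curve of genus $g$ meeting $U$; it lifts uniquely to $Y_0$. We have an exact sequence
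\[
0\longrightarrow f^*(\Ic/\Ic^2)/\text{torsion}\longrightarrow f^*\Omega_{\PP}\longrightarrow f^*\Omega_Y\longrightarrow0,
\]
whose first term is a vector bundle of rank $e$ with determinant $f^*\Jc$. By b) and Riemann--Roch,
\begin{equation}\label{dimension}
\dim_{[f]}\Mor(C,Y)\ \geq\ -K^\sharp\cdot f+d(1-g).
\end{equation}

\step{The class $K^\sharp+P$ is pseudo-effective on $Y_0$.}
Suppose not. By a), there is a curve $f$ meeting $U$ with $(K^\sharp+P)\cdot f<0$. Put $\delta=-K^\sharp\cdot f$. Choose a $\Q$-line bundle $P_1$ on $Y$ such that $P_1-P$ is ample and $P_1\cdot f<\delta$. It suffices to find a rational curve $\Gamma$ meeting $U$ with $P_1\cdot\Gamma<2d$, since this contradicts the hypothesis. In characteristic zero it is given by d).

In characteristic $p$, compose $f$ with a Frobenius morphism of large degree $q$. The genus $g$ of the source is unchanged. Choose a set $B$ of $\lfloor q\delta/d\rfloor-g$ points that map into $U$. Prescribing the images of these points lowers the dimension by at most $d|B|$. So by~\eqref{dimension} the new morphism deforms, with the images of $B$ fixed, in a family of dimension at least $d$. By c), there is a rational curve meeting $U$ with $P_1\cdot\Gamma\leq2q(P_1\cdot f)/|B|$. When $q$ tends to infinity this bound tends to $2d(P_1\cdot f)/\delta$, which is less than $2d$.

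\medskip
Finally, the pullback of $P'-P$ to $Y_0$ is big. Hence $K^\sharp+P'$ is big, and some multiple of it has a nonzero section. We restrict this section to $U$.
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{99}

\bibitem{SGA6}
P.~Berthelot, A.~Grothendieck and L.~Illusie (eds.).
\emph{Th\'eorie des intersections et th\'eor\`eme de Riemann--Roch (SGA~6)}. Lecture Notes in Math. 225, Springer, 1971.

\bibitem{BMP}
B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron and J.~Witaszek.
Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic. \emph{Publ. Math. IH\'ES} 138, 2023.

\bibitem{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan.
Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.} 23, 2010.

\bibitem{BDPP}
S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell.
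The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension. \emph{J. Algebraic Geom.} 22, 2013.

\bibitem{Br}
S.~Brochard.
Finiteness theorems for the Picard objects of an algebraic stack. \emph{Adv. Math.} 229, 2012.

\bibitem{CTX}
P.~Cascini, H.~Tanaka and C.~Xu.
On base point freeness in positive characteristic. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.

\bibitem{De}
O.~Debarre.
\emph{Higher-dimensional algebraic geometry}. Universitext, Springer, 2001.

\bibitem{FW}
G.~Faltings and G.~W\"ustholz.
Diophantine approximations on projective spaces. \emph{Invent. Math.} 116, 1994.

\bibitem{FL}
M.~Fulger and B.~Lehmann.
Zariski decompositions of numerical cycle classes. \emph{J. Algebraic Geom.} 26, 2017.

\bibitem{FGA}
A.~Grothendieck.
Les sch\'emas de Picard: th\'eor\`emes d'existence. \emph{S\'eminaire Bourbaki}, exp.~232, 1962.

\bibitem{HW}
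C.~Hacon and J.~Witaszek.
On the relative minimal model program for fourfolds in positive and mixed characteristic. \emph{Forum Math. Pi} 11, 2023.

\bibitem{Ka}
Y.~Kawamata.
On the length of an extremal rational curve. \emph{Invent. Math.} 105, 1991.

\bibitem{KM}
S.~Keel and S.~Mori.
Quotients by groupoids. \emph{Ann. of Math.} 145, 1997.

\bibitem{Kl}
S.~Kleiman.
Toward a numerical theory of ampleness. \emph{Ann. of Math.} 84, 1966.

\bibitem{Ko90}
J.~Koll\'ar.
Projectivity of complete moduli. \emph{J. Differential Geom.} 32, 1990.

\bibitem{Ko96}
J.~Koll\'ar.
\emph{Rational curves on algebraic varieties}. Ergebnisse der Math. 32, Springer, 1996.

\bibitem{Ko21}
J.~Koll\'ar.
Seshadri's criterion and openness of projectivity. arXiv:2105.06242.

\bibitem{LMB}
G.~Laumon and L.~Moret-Bailly.
\emph{Champs alg\'ebriques}. Ergebnisse der Math. 39, Springer, 2000.

\bibitem{LM}
S.~Lyu and T.~Murayama.
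The relative minimal model program for excellent algebraic spaces and analytic spaces in equal characteristic zero. arXiv:2209.08732.

\bibitem{MM}
Y.~Miyaoka and S.~Mori.
A numerical criterion for uniruledness. \emph{Ann. of Math.} 124, 1986.

\bibitem{Mo}
S.~Mori.
Threefolds whose canonical bundles are not numerically effective. \emph{Ann. of Math.} 116, 1982.

\bibitem{Pe}
T.~Peternell.
Algebraicity criteria for compact complex manifolds. \emph{Math. Ann.} 275, 1986.

\bibitem{Ra}
M.~Raynaud.
\emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}. Lecture Notes in Math. 119, Springer, 1970.

\bibitem{Sh}
V.~V.~Shokurov.
Letters of a bi-rationalist. I. A projectivity criterion. \emph{Contemp. Math.} 207, 1997.

\bibitem{St}
The Stacks Project Authors.
\emph{The Stacks Project}.

\bibitem{TY}
T.~Takamatsu and S.~Yoshikawa.
Minimal model program for semi-stable threefolds in mixed characteristic. \emph{J. Algebraic Geom.} 32, 2023.

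\bibitem{Ta}
H.~Tanaka.
Behavior of canonical divisors under purely inseparable base changes. \emph{J. Reine Angew. Math.} 744, 2018.

\bibitem{VP}
D.~Villalobos-Paz.
Moishezon spaces and projectivity criteria. arXiv:2105.14630.

\bibitem{Wa}
J.~Waldron.
The cone theorem for effective fourfold pairs in characteristic $p>5$. arXiv:2608.14236.

\end{thebibliography}
\end{document}
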